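# Absence of a roughening transition for quasicrystalline surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The surface of a crystal loses its facet and becomes rough above a finite temperature. In the late 1980s physicists predicted that this never happens to a quasicrystal. We prove the prediction for two dimensional height models. The surface tension has a cusp at zero slope, at every temperature, in three cases: a) the heights range over the Fibonacci chain, or over any one dimensional cut-and-project set with an interval window; b) the heights are integers in a Sturmian potential; c) the interaction is Gaussian and the potential is a sum of incommensurate cosines. In the first two cases height differences have exponential tails, uniformly in the distance. The same holds for a generic potential over any infinite minimal dynamical system.

**Contents.** 1. Introduction. 2. Definition and Results. 3. Strategy of the Proof. 4. Free energy and contours. 5. Barriers in a stack. 6. Incommensurate charges. Appendix A. Cut-and-project sets.

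## 1. Introduction

A height model describes the surface of a solid by a number $\varphi_x$ over each site of $\mathbb Z^2$, with statistical weight
$$
\exp\Big\{-\sum_{x\sim y}U(\varphi_x-\varphi_y)\Big\}\prod_x\nu(d\varphi_x).\tag{1.1}
$$
The function $U$ is the cost of a step. The measure $\nu$, which we call the *substrate*, records the positions and the binding energies of the atomic planes. For a crystal $\nu$ is periodic, and there are two regimes.

a. At low temperature the surface is *smooth*. Height differences are bounded, and the surface tension has a cusp at zero slope. The cusp measures the free energy of a step and produces a facet in the equilibrium shape; see [Bricmont, El Mellouki and Fröhlich, 1986].

b. At high temperature the surface is *rough*. The variance of $\varphi_x-\varphi_y$ grows like $\log|x-y|$.

Chui and Weeks [1976] related the transition to the two dimensional Coulomb gas, and Fröhlich and Spencer [1981] proved that the rough phase exists. The periodic case is now well understood. There are other proofs of roughness [Aizenman et al., 2021], a dichotomy between the two phases [Lammers, 2022], and Gaussian scaling limits at high temperature [Bauerschmidt, Park and Rodriguez, 2024]. A recent preprint extends these limits to the whole rough phase [OpenAI, 2026].

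The roughening of quasicrystals was taken up by Garg and Levine [1987], Henley and Lipowsky [1987] and Lipowsky and Henley [1988]; see also [Toner, 1991]. The prediction that came out of this work is that a two dimensional surface on a quasiperiodic substrate is smooth at *every* temperature. The reason is a power counting. If $U(t)=\beta t^2/2$, a harmonic $\cos k\varphi$ in the substrate is a relevant perturbation of the free field when $k^2<8\pi\beta$. In a crystal $|k|$ is bounded below, so all harmonics are irrelevant for small $\beta$. In a quasicrystal the wave numbers accumulate at zero.

To our knowledge this prediction has not been proved for any quasiperiodic substrate. The long waves have small amplitudes of both signs. These are renormalized by infinitely many short waves, whose amplitudes are not small, and one has to exclude cancellations. The classical proofs of Debye screening [Brydges and Federbush, 1980; Yang, 1987] concern periodic potentials. The non-perturbative theory of height functions uses the shift and reflection symmetries of $\mathbb Z$, which are absent here.

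In this paper we prove the prediction for the standard models. For atomic planes arranged as in the Fibonacci chain we avoid Fourier analysis, and use the pairs of admissible arrangements that differ by the motion of a single plane. For sums of cosines we use a correlation inequality to isolate one long wave.

Several tools come from earlier work. We combine the Peierls argument with chessboard estimates as in [Fröhlich and Lieb, 1978], and control large gradients by chessboard estimates as in [Miłoś and Peled, 2015]. The edge variables and the reflection of clusters in a level go back to [Evertz et al., 1991], [Sheffield, 2005] and [Cohen-Alloro and Peled, 2020]. The local gain in Section 5 is in the spirit of the enhancements of Aizenman and Grimmett [1991]. The contours of block averages in Section 6 follow the pattern of [Glimm, Jaffe and Spencer, 1975]. The use of the inequality of Regev and Stephens-Davidowitz [2017] for height models, together with Gaussian mixtures, is taken from [Aizenman et al., 2021].

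## 2. Definition and Results

We write $|\cdot|$ for the maximum norm and for the distance that it induces on a torus. The *interaction* $U$ is even, continuous and strictly increasing on $[0,\infty)$, with $U(0)=0$ and $\liminf_{t\to\infty}U(t)/t>0$. Examples are $\beta|t|$ and $\beta t^2/2$. A substrate is of one of two kinds.

- It is *atomic* if $\nu=\sum_{s\in S}\nu(s)\delta_s$, where $S$ is unbounded in both directions, and the gaps of $S$ and the weights $\nu(s)$ are bounded above and away from zero. We set $\nu(s)=0$ off $S$.
- It is *diffuse* if it has a density bounded above and away from zero. In this case we always take $U(t)=\beta t^2/2$.

The temperature is included in $U$ and $\nu$.

Let $\Lambda_L=\{1,\dots,L\}^2$. Let $Z_L(\xi)$ be the total weight (1.1) of the heights in $\Lambda_L$, with heights $\xi_x$ outside; the sum in (1.1) runs over the edges that touch $\Lambda_L$. For a slope $u\in\mathbb R^2$, let $\xi^u_x$ be the largest point of $\operatorname{supp}\nu$ not exceeding $u\cdot x$. The *surface tension* is
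$$
\sigma(u):=-\limsup_{L\to\infty}L^{-2}\log Z_L(\xi^u).
$$
For $u=0$ the limit exists, by Lemma 3.1. We say that the model *has a facet* if, for some $\kappa>0$,
$$
\sigma(u)\ge\sigma(0)+\kappa|u|\qquad\text{for all }u\in\mathbb R^2.\tag{2.1}
$$

On the torus $\mathbb T_M=(\mathbb Z/M\mathbb Z)^2$, let $\mathcal Z_M(J)$ be the total weight of the configurations with all heights in the interval $J$. Let $\mathbb P_M$ be the normalized weight for $J=[-M^3,M^3]$, and call its partition function $\mathcal Z_M$. The cutoff only serves to make the weight finite. We say that the model *has bounded fluctuations* if there are $M_0,C,c>0$ such that
$$
\mathbb P_M(|\varphi_x-\varphi_y|\ge t)\le Ce^{-ct}\tag{2.2}
$$
for all multiples $M$ of $M_0$, all $x,y\in\mathbb T_M$ and all $t>0$.

A *stack* is an atomic substrate that is repetitive: for every $N$, the set of $b$ with $\nu(b+\cdot)=\nu$ on $[-N,N]$ has bounded gaps. Its *hull* consists of the measures that agree on each $[-N,N]$ with some translate of $\nu$. We consider two hypotheses.

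**(H1)** The hull contains $\nu^*$ and $\nu^{**}$ with $\nu^*\le\nu^{**}$ and $\nu^*(0)<\nu^{**}(0)$.

**(H2)** The hull contains $\nu^*$ with $\nu^*(-s)\le\nu^*(s)$ for all $s>0$, and with strict inequality at some $s_*>0$.

If $\nu(s)=e^{-\beta v(s)}$ on $S$, these hypotheses do not depend on $\beta>0$.

**Theorem 2.1.** *If a stack satisfies (H1) or (H2), then for every interaction $U$ the model has a facet and bounded fluctuations. This applies to the following substrates.*

a. *The counting measure on $\{s:(s,s^\star)\in\mathcal L,\ s^\star\in W\}$. Here $\mathcal L\subset\mathbb R^2$ is a lattice on which both coordinates are injective, and $W$ is any nonempty bounded half-open interval.*

b. *The measure on $\mathbb Z$ with weight $g_1$ if $s\alpha+\theta\in[0,w)\bmod 1$, and $g_0$ otherwise. Here $\alpha$ is irrational, $0<w<1$, $\theta$ is arbitrary, and $g_0\ne g_1$ are positive.*

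The Fibonacci chain is an instance of a. The Sturmian potentials are the case $w=\alpha$ of b.

**Theorem 2.2.** *Let $U(t)=\beta t^2/2$ and*
$$
\nu(ds)=\exp\Big\{\sum_{j=1}^r z_j\cos q_js\Big\}\nu_0(ds),\qquad \beta,\ z_j,\ q_j>0 .
$$
*Suppose that either $\nu_0$ is Lebesgue measure and $q_1/q_2$ is irrational, or $\nu_0$ is the counting measure on $\mathbb Z$ and $q_1/2\pi$ is irrational. Then the model has a facet.*

**Theorem 2.3.** *Let $T$ be a minimal homeomorphism of an infinite compact metric space $\Omega$. Fix $\omega\in\Omega$ and an interaction $U$. For all $V$ in a dense $G_\delta$ subset of $C(\Omega)$, the model with interaction $\beta U$ and substrate $\sum_{s\in\mathbb Z}e^{-\beta V(T^s\omega)}\delta_s$ has a facet and bounded fluctuations for every $\beta>0$.*

**Remarks.**

a. No parameter has to be large or small. In Theorem 2.1.b the ratio $g_1/g_0$ may be arbitrarily close to $1$. At $g_1=g_0$ one recovers the solid-on-solid and discrete Gaussian models, which are rough at high temperature.

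b. A periodic stack satisfies neither hypothesis, since a non-negative periodic function with mean zero vanishes.

c. The second case of Theorem 2.2, with $r=1$, is the Harper potential. The first case is a lattice Coulomb gas with incommensurate charges $\pm q_j$; see (6.3).

d. We do not treat every aperiodic stack; the Thue–Morse sequence, for example, is left open. As in the effective models of the physics literature, the substrate is the same at every site $x$, and the proof uses this. We do not determine how $\kappa$ depends on the temperature.

## 3. Strategy of the Proof

All members of the hull have the same free energy, because each of their finite pieces occurs in $\nu$. Under (H1), a surface in $\nu^*$ with many steps across the level $0$ would gain, when moved to $\nu^{**}$, an amount proportional to the length of those steps. Such steps must therefore already have a cost in $\nu^*$. Under (H2) the gain comes from reflecting parts of the surface in the level $0$. Levels that look like this one occur with bounded gaps, and a tilted surface has to cross them.

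Below, $C$ and $c$ denote positive constants whose values may change.

### 3.1. Free energy and edge variables

**Lemma 3.1.** *There is a number $P$ such that*
$$
\lim_L L^{-2}\log Z_L(\xi^0)=\lim_M M^{-2}\log\mathcal Z_M=P,\qquad
\sup_{|J|\le3M^3}\mathcal Z_M(J)\le e^{PM^2+o(M^2)} .
$$
*Moreover, for every $\varepsilon>0$ there is a bounded interval $J$ with $\liminf_M M^{-2}\log\mathcal Z_M(J)\ge P-\varepsilon$.*

Let $\lambda$ be the probability measure on $(0,\infty)$ with $\lambda([t,\infty))=e^{-U(t)}$. For each edge $e=xy$ we replace $e^{-U(\varphi_x-\varphi_y)}$ by
$$
\mathbf 1\{\rho_e\ge|\varphi_x-\varphi_y|\}\,\lambda(d\rho_e).
$$
This leaves the law of $\varphi$ unchanged, and we still write $\mathbb P_M$ for the joint law. For $b\in\mathbb R$, call $e$ *$b$-closed* if
$$
|\varphi_x-b|+|\varphi_y-b|\le\rho_e ,
$$
and *$b$-open* otherwise. The two ends of a $b$-open edge lie strictly on the same side of $b$.

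**Lemma 3.2.** *There are $a>0$ and $C_0\ge1$ such that, for all large even $M$ and every set $F$ of edges,*
$$
\mathbb E_M\exp\Big\{a\sum_{e\in F}\rho_e\Big\}\le C_0^{|F|}.
$$

### 3.2. Blocks and barriers

Fix an integer $\ell\ge2$, and let $M$ be a multiple of $16\ell$. The *blocks* are the squares $z+[-4\ell,4\ell]^2$ with $z\in\ell\mathbb Z^2$. They form $64$ tilings of the torus, each with $n=M^2/(64\ell^2)$ blocks; adjacent blocks of a tiling share a side. A *chain* is a sequence of distinct blocks whose consecutive centres are at distance $\ell$. At most $8^m$ chains of $m$ blocks start at a given block.

A *block event* depends only on the variables in a block, and is invariant under the reflections of the block in its two axes. For a block event $A$ set
$$
\|A\|:=\mathbb P_M(A\text{ occurs in every block of a given tiling})^{1/n}.
$$
The measure $\mathbb P_M$ is reflection positive in lines of sites. Indeed, given the variables on the reflection lines, the two halves of the torus are independent and their laws are mirror images. The chessboard estimate [Fröhlich et al., 1978; Biskup, 2009, Section 5] then gives, for distinct blocks $B_i$ of one tiling,
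$$
\mathbb P_M(A_i\text{ occurs in }B_i\text{ for all }i)\le\prod_i\|A_i\|,\qquad \|A\cup A'\|\le\|A\|+\|A'\|.\tag{3.1}
$$
The first bound also holds for non-negative functions in place of events, and for the tiling by unit squares.

Set $\eta=10^{-5}$ and $\delta=\eta^{64}$. A *system of barriers* consists of an integer $\ell$, a discrete set of levels $\mathcal B\subset\mathbb R$ with gaps at most some $G<\infty$, and block events $E_b$, $b\in\mathcal B$. We require two properties for all large multiples $M$ of $16\ell$.

**(Rarity)** The number $X$ of levels $b$ for which $E_b$ occurs in a block satisfies $\|X\ge j\|\le\delta^j$ for all $j\ge1$.

**(Separation)** Let $\Gamma^-$ and $\Gamma^+$ be connected sets of sites. Suppose that $\varphi<b$ on the $10\ell$-neighbourhood of $\Gamma^-$, that $\varphi>b$ on that of $\Gamma^+$, and that all edges inside these neighbourhoods are $b$-open. Then $E_b$ occurs in every block of a chain of some length $m\ge1$, and one of $\Gamma^\pm$ lies entirely within distance $10\ell m$ of the first centre of the chain.

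**Theorem 3.3.** *A model with a system of barriers has bounded fluctuations. Moreover, there is $\kappa>0$ such that*
$$
\limsup_L L^{-2}\log Z_L(\xi)\le P-\kappa|u|
$$
*for all $u\ne0$ and all $\xi:\mathbb Z^2\to\operatorname{supp}\nu$ for which $\xi_x-u\cdot x$ is bounded. In particular the model has a facet.*

**Theorem 3.4.** *A stack that satisfies (H1) or (H2) has a system of barriers, for every $U$.*

For Theorem 2.2 we need two more results.

**Theorem 3.5.** *There is an absolute constant $c_0>0$ with the following property. Let $U(t)=\beta t^2/2$ and $\tilde\nu(ds)=e^{\varepsilon(\cos ks+g(s))}ds$, where*
$$
k>0,\qquad 0<\varepsilon\le\tfrac12,\qquad |g|\le\tfrac1{10},\qquad k^2\log(1/\varepsilon)\le c_0\beta.\tag{3.2}
$$
*Then there is a system of barriers.*

**Lemma 3.6.** *For $\nu$ as in Theorem 2.2, there is a substrate $\tilde\nu$ as in Theorem 3.5 whose partition functions $\tilde Z_L$ satisfy, for all $L$ and $\xi$,*
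$$
\frac{Z_L(\xi)}{Z_L(0)}\le\frac{\tilde Z_L(\xi)}{\tilde Z_L(0)}.
$$

Theorem 2.1 follows from Theorems 3.3 and 3.4; its two examples are checked in Appendix A. Theorem 2.2 follows from Lemma 3.6 with $\xi=\xi^u$, together with Lemma 3.1 and Theorems 3.3 and 3.5. Theorem 2.3 is proved in Section 5.5.

## 4. Free energy and contours

### 4.1. Proof of Lemma 3.2

Choose $a>0$ with $U(t)\ge3a|t|-C$. Then $\int_{\rho\ge|t|}e^{2a\rho}\lambda(d\rho)\le Ce^{-a|t|}$. Consider a connected subgraph with $v$ sites, one of its sites $x$, and a unit interval $I$. Integrating along a spanning tree gives
$$
\int\mathbf 1\{\varphi_x\in I\}\,e^{2a\sum_e\rho_e}\,d(\text{weight})\le C^{v}.\tag{4.1}
$$
Fix $R\ge1$ with $\nu([0,R])>0$. The configurations with all heights in $[0,R]$ have weight at least $C^{-v}$. Hence $\mathbb E_Me^{2a\sum_e\rho_e}\le C^{M^2}$.

For a unit square, let $f=\exp\{a\sum\rho_e\}$, with the sum over its four sides. The product of $f$ over all unit squares is $e^{2a\sum_e\rho_e}$, so $\|f\|\le C$. Cover $F$ by at most $|F|$ unit squares and apply the chessboard estimate. ∎

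### 4.2. Proof of Lemma 3.1

Consider an $h\times h$ box with free boundary conditions. Let $Q_h$ be the supremum, over its sites $x$ and over unit intervals $I$, of the weight of $\{\varphi_x\in I\}$. By Section 4.1, $C^{-h^2}\le Q_h\le C^{h^2}$.

*Upper bound.* Partition $\mathbb T_M$ into $h\times h$ boxes and $O(hM)$ single sites. Of the edges between different pieces, keep only those of a spanning tree. This increases the weight. We have
$$
\sup_s\sum_{i\in\mathbb Z}\max_{t\in[i,i+1]}e^{-U(t-s)}<\infty .
$$
So, integrating from the leaves, each box contributes at most $CQ_h$ and each single site at most $C$. The root contributes a further factor $|J|+1$. The same argument applies to $Z_L(\xi^0)$. Thus all the upper limits in the lemma are at most $h^{-2}\log(CQ_h)$.

*Lower bound.* Choose $x$ and $I$ with weight at least $Q_h/2$. By (4.1), half of this weight comes from configurations with $\sum_e\rho_e\le Ch^2$. Their heights lie within $Ch^2$ of $I$. Hence we can prescribe a unit interval for each boundary site of the box and retain weight at least $Q_he^{-Ch\log h}$, with all heights in a bounded interval.

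Fill $\Lambda_L$ with copies of this constrained box, adjacent copies being mirror images. An edge between two copies joins sites with the same prescribed interval, so it costs at most $U(1)$. Put the remaining $O(hL)$ heights in $[0,R]$. The edges that touch these sites or the boundary cost $O(L)$ in total, for fixed $h$. The same construction works on the torus. Thus the lower limits are at least $h^{-2}\log Q_h-Ch^{-1}\log h$, and this is achieved with heights in a bounded interval that depends only on $h$.

Letting $h\to\infty$ in the two bounds proves the lemma, with $P=\lim_h h^{-2}\log Q_h$. ∎

### 4.3. Contours

Declare each edge of a square lattice torus open or closed, and let $\mathcal C$ be an open cluster. Thicken $\mathcal C$ by drawing small squares around its sites and thin strips along its open edges. The boundary of the thickened cluster is a union of disjoint loops. Along any arc of a loop, the sites that are passed form a walk on open edges. The faces that are visited form a dual walk; it crosses only closed edges, each of which has an end on the first walk.

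**Lemma 4.1.** *Let $\Gamma$ be a nonempty connected set of sites disjoint from $\mathcal C$. Some loop $\gamma$ crosses a closed edge and has the following property: one of $\mathcal C$ and $\Gamma$ lies entirely within distance $2\operatorname{diam}\gamma$ of every point of $\gamma$.*

*Proof.* A loop whose diameter is at least a quarter of the side of the torus has this property. Suppose there is none. Then each loop bounds a disc of the same diameter. If one of the discs contains $\mathcal C$, we are done. Otherwise the thickened cluster is the complement of the discs, and the connected set $\Gamma$ lies in one of them. A loop that crosses no closed edge lies inside one face and encloses no site, so it is not the one selected. ∎

### 4.4. Proof of Theorem 3.3

Fix chains $\gamma_1,\dots,\gamma_K$. Suppose there are distinct levels $b_i$ such that $E_{b_i}$ occurs throughout $\gamma_i$. Then in each block $X$ is at least the number of chains through that block. Apply (3.1) to each of the $64$ tilings and take the geometric mean. The probability that such levels exist is at most
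$$
\eta^{|\gamma_1|+\dots+|\gamma_K|}.\tag{4.2}
$$

*Fluctuations.* Let $Y$ be the sum of $\rho_e$ over the edges inside the $10\ell$-neighbourhoods of $x$ and $y$. By Lemma 3.2, $\mathbb P_M(Y\ge t/4)\le Ce^{-at/4}$.

Suppose that $Y<t/4$ and $\varphi_y-\varphi_x\ge t$. Separation then applies, with $\Gamma^-=\{x\}$ and $\Gamma^+=\{y\}$, to every level in $(\varphi_x+t/4,\varphi_y-t/4)$. There are at least $K=\lfloor t/4G\rfloor$ such levels. By (4.2), the probability of this case is at most
$$
\Big(\sum_{m\ge1}2(21m)^2(8\eta)^m\Big)^K\le2^{-K}.
$$
Exchanging $x$ and $y$ completes the proof of (2.2).

*Facet.* Let $L'$ be the least multiple of $8\ell$ with $L'\ge L+81\ell$, and put $M=2L'$. Regard $\mathbb T_M$ as four reflected copies of the square $[-40\ell,L'-40\ell]^2$. Call *collar* the part of these copies outside the copies of $\Lambda_L$.

Let $\rho_0=2+\sup_{x\sim y}|\xi_x-\xi_y|$. Let $\mathcal A$ be the event that $\varphi_x\in[\xi_x,\xi_x+M^{-3}]$ at all collar sites, and $\rho_e\le\rho_0$ on all edges inside the collar. Let $Z'_L(\xi)$ be the part of $Z_L(\xi)$ with all heights in $[-M^3,M^3]$. By (4.1),
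$$
Z_L(\xi)-Z_L'(\xi)\le C^{L^2}e^{-cL^3}.\tag{4.3}
$$
In the atomic case $\mathcal A$ forces $\varphi=\xi$ on the collar. In the diffuse case, moving a boundary height by $M^{-3}$ changes the energy in $Z'_L$ by $O(1)$. The collar has $O(L)$ sites and edges, so in both cases
$$
\mathcal Z_M\,\mathbb P_M(\mathcal A)\ge e^{-O(L\log L)}Z'_L(\xi)^4.\tag{4.4}
$$

In one copy, consider the boundary of $[-20\ell,L+20\ell]^2$. Let $x^-$ and $x^+$ be corners where $u\cdot x$ is smallest and largest. Let $\Gamma^\pm$ be straight segments of this boundary, of length $\lfloor L/4\rfloor$, that start at $x^\pm$. We have $u\cdot(x^+-x^-)\ge|u|L$, while $u\cdot x$ varies by at most $|u|L/4$ along each segment. So on $\mathcal A$, separation applies to all levels in an interval of length $|u|L/2-O(1)$.

For large $L$ there are at least $K=\lceil|u|L/3G\rceil$ such levels. Each gives a chain of at least $m=\lceil L/100\ell\rceil$ blocks, because $\Gamma^\pm$ have diameter $\lfloor L/4\rfloor$. Keep the first $m$ blocks of each chain. By (4.2),
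$$
\mathbb P_M(\mathcal A)\le\big(M^2(8\eta)^m\big)^K\le e^{-mK}.
$$
Together with (4.3), (4.4) and Lemma 3.1, this proves the claim with $\kappa=1/(1200\ell G)$. ∎

## 5. Barriers in a stack

Sections 5.1–5.4 prove Theorem 3.4. We choose three parameters in this order: a threshold $D$, the scale $\ell$, and a range $N$. Under (H2) we take $N\ge s_*$.

By repetitivity, the levels $b$ with
$$
\nu(b+\cdot)=\nu^*\quad\text{on }[-N,N]
$$
have bounded gaps. Let $\mathcal B$ be a subset of them whose gaps are bounded and at least $3N$.

Let $E_b$ be the event that the block contains:

- a set $\mathcal C$ of sites with $\varphi<b$, connected by $b$-open edges of the block;
- a self-avoiding dual path of $\ell$ steps, such that every edge it crosses is $b$-closed, has an end in $\mathcal C$, and has both ends in the interior of the block.

### 5.1. Separation

Apply Lemma 4.1 to the $b$-open cluster that contains $\Gamma^-$, and to $\Gamma=\Gamma^+$. Let $d$ be the diameter of the resulting loop $\gamma$. If $d\le4\ell$, there is a closed edge inside one of the two $10\ell$-neighbourhoods, which is excluded. So $d>4\ell$.

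Let $z\in\ell\mathbb Z^2$ be within distance $\ell/2$ of a point of $\gamma$. Follow $\gamma$ from that point until it leaves $z+[-2\ell,2\ell]^2$. The dual walk of this arc spans a distance at least $\ell$, so $E_b$ occurs in the block centred at $z$.

These centres contain a chain of $m\ge d/\ell$ blocks. One of $\Gamma^\pm$ lies within $2d+\ell/2\le10\ell m$ of its first centre.

### 5.2. Large edge variables

Let $Y$ be the sum of $\rho_e$ over a block. An edge belongs to at most two blocks of a tiling, so Lemma 3.2 gives
$$
\|Y\ge y\|\le C_0^{128\ell^2}e^{-ay/2}.
$$
Given $\ell$, we choose $N$ so large that
$$
\|Y\ge Nj/2\|\le(\delta/4)^j\qquad\text{for all }j\ge1.\tag{5.1}
$$
If $E_b$ occurs, the block contains a $b$-closed edge, and hence $|\varphi_x-b|\le Y$ throughout the block. Therefore $X\ge j\ge2$ implies $2Y\ge3N(j-1)\ge Nj$. This proves rarity for $j\ge2$.

It remains to treat $j=1$. Call an edge *hot* if it shares an end with an edge, possibly itself, on which $\rho>D$. Let $H$ be the event that some self-avoiding dual path of $\ell$ steps, crossing only edges with both ends in the interior of the block, crosses more than $\ell/2$ hot edges.

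On $H$, at least $\ell/14$ edges have $\rho>D$, among the at most $7\ell$ edges that share an end with a crossed edge. These edges belong to no other block of the tiling. Sum over the path and over this set of edges in each block, and use Lemma 3.2. If $C_0e^{-aD}\le1$, we obtain
$$
\|H\|\le64\ell^2\,4^\ell\,2^{7\ell}\,(C_0e^{-aD})^{\ell/14}.
$$
We fix $D$, independently of $\ell$ and $N$, so that
$$
\|H\|\le64\ell^22^{-\ell}.\tag{5.2}
$$

Call a site *exposed* at level $b$ if the heights of its four neighbours are within $2D$ of $b$. Both ends of a $b$-closed edge that is not hot are exposed.

Let $F_b$ be the event that $|\varphi-b|\le N$ on the block, and that some set of sites below $b$, connected by $b$-open edges of the block, contains at least $\ell/8$ exposed interior sites. We have shown that
$$
\{X\ge1\}\subset\{Y\ge N/2\}\cup H\cup\bigcup_{b\in\mathcal B}F_b.\tag{5.3}
$$

Suppose that $\bigcup_bF_b$ occurs in every block of a tiling. Adjacent blocks share sites and the levels are at least $3N$ apart, so the level $b$ is the same in all blocks. It has $O(M^3)$ possible values. Fix one, and translate it to $0$. All heights now lie in $[-N,N]$, where the substrate is $\nu^*$.

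The sets in the definition of $F_0$ contain at least $n\ell/16$ exposed sites of one parity. At the price of a factor $2$ we fix this parity, and call it even. Let $\mathcal W$ be the unnormalized weight of the resulting event. We prove that
$$
\mathcal W\le(8\ell+1)^{2n}(1-c_1)^{n\ell/16}\sup_{|J|=2N}\mathcal Z_M(J),\tag{5.4}
$$
where $c_1>0$ depends on $D$, but not on $\ell$ or $N$.

### 5.3. Proof of (5.4)

*Under (H1).* Keep only two constraints: the heights lie in $[-N,N]$, and at least $n\ell/16$ even sites are exposed. Integrate out $\rho$ and fix the heights at the odd sites. These determine which even sites are exposed. The sum over the even heights is a product of factors
$$
\mu_x^*=\sum_{|s|\le N}\nu^*(s)\prod_{y\sim x}e^{-U(s-\varphi_y)}.
$$
Define $\mu_x^{**}$ in the same way from $\nu^{**}$. Then $\mu_x^*\le\mu_x^{**}\le C$. At an exposed site, the term $s=0$ gives
$$
\mu_x^{**}-\mu_x^*\ge\big(\nu^{**}(0)-\nu^*(0)\big)e^{-4U(2D)}.
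$$
So $\mu_x^*\le(1-c_1)\mu_x^{**}$ at such a site. At the odd sites use $\nu^*\le\nu^{**}$.

Thus $\mathcal W$ is at most $(1-c_1)^{n\ell/16}$ times the torus partition function of $\nu^{**}$ restricted to $[-N,N]$. Since $\nu^{**}$ belongs to the hull, that partition function equals $\mathcal Z_M(J)$ for an interval $J$ of length $2N$. This proves (5.4).

*Under (H2).* Integrate out $\rho$, but record which edges are $0$-open. With $s=|\varphi_x|$ and $s'=|\varphi_y|$, the edge $xy$ receives the factor
$$
w_{xy}(s,s')=\begin{cases}e^{-U(s+s')}&\text{if it is closed},\\ e^{-U(s-s')}-e^{-U(s+s')}&\text{if it is open}.\end{cases}
$$
The only condition on the signs is that the two ends of an open edge have the same sign.

In each block choose a *root* in the set that appears in $F_0$. There are at most $(8\ell+1)^{2n}$ choices of the roots. Fix them, and let $\mathcal K$ be the union of their open clusters in the whole torus. The heights are negative on $\mathcal K$, and $\mathcal K$ contains at least $n\ell/16$ exposed even sites. We keep only these constraints and $|\varphi|\le N$.

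Fix the set of open edges, the heights outside $\mathcal K$, and the absolute values of the heights at the odd sites of $\mathcal K$. These data determine $\mathcal K$ and the exposed even sites. Let $\mathcal W^-$ and $\mathcal W^+$ be the weights of the configurations with these data and with $\varphi<0$, respectively $\varphi>0$, on $\mathcal K$. All edges that leave $\mathcal K$ are closed. Hence, with a common factor $\mathcal W_0$,
$$
\mathcal W^\pm=\mathcal W_0\prod_{x\in\mathcal K\text{ odd}}\nu^*(\pm|\varphi_x|)\prod_{x\in\mathcal K\text{ even}}\mu_x^\pm,\qquad
\mu_x^\pm=\sum_{0<s\le N}\nu^*(\pm s)\prod_{y\sim x}w_{xy}(s,|\varphi_y|).
$$
By (H2), each factor of $\mathcal W^-$ is at most the corresponding factor of $\mathcal W^+$. Also $\mu_x^+\le C$.

Let $x\in\mathcal K$ be even and exposed, and let $s_0>0$ be the least nonzero value of $|s|$ on $\operatorname{supp}\nu^*$. If $xy$ is closed, then $w_{xy}(s_*,|\varphi_y|)\ge e^{-U(s_*+2D)}$. If $xy$ is open, then $|\varphi_y|\in[s_0,2D]$. On this compact range $w_{xy}(s_*,\cdot)$ is continuous and positive, because $U$ is strictly increasing. The term $s=s_*$ therefore gives $\mu_x^+-\mu_x^-\ge c$, so that $\mu_x^-\le(1-c_1)\mu_x^+$.

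We conclude that $\mathcal W^-\le(1-c_1)^{n\ell/16}\mathcal W^+$. For fixed roots, different data give disjoint sets of configurations. So the sum of $\mathcal W^+$ over the data is at most the torus partition function of $\nu^*$ restricted to $[-N,N]$. This proves (5.4).

### 5.4. Choice of the scale

By Lemma 3.1, $\sup_{|J|=2N}\mathcal Z_M(J)/\mathcal Z_M\le e^{o(M^2)}$. Taking the $n$-th root in (5.4) gives
$$
\limsup_{M\to\infty}\Big\|\bigcup_bF_b\Big\|\le(8\ell+1)^2(1-c_1)^{\ell/16}.\tag{5.5}
$$
Choose $\ell$ so that the right hand sides of (5.2) and (5.5) are at most $\delta/8$. Then choose $N$ as in (5.1). By (5.3), $\|X\ge1\|\le\delta$ for large $M$. This completes the proof of Theorem 3.4. ∎

### 5.5. Proof of Theorem 2.3

Fix $m\in\mathbb N$, $V_0\in C(\Omega)$ and $0<\theta<1$. We find a nonempty open set of potentials, within $2\theta$ of $V_0$, that have a system of barriers for all $\beta\in[1/m,m]$. By Theorem 3.3 and Baire's theorem, this suffices.

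We use the argument for (H1), with $\nu$ in the role of $\nu^*$ and a substrate $\nu'\ge\nu$ on $\mathbb Z$ in the role of $\nu^{**}$. That argument needs only the following:

- the gaps of $\mathcal B$ are bounded and at least $3N$;
- $\nu'(b)\ge e^{\theta/m}\nu(b)$ for $b\in\mathcal B$;
- the free energies in Lemma 3.1 satisfy $P(\nu')\le P(\nu)+1/(100\ell^2)$.

Indeed, the last condition multiplies (5.5) by at most $e^{0.64}<2$. The parameters $D,c_1,\ell,N$ can be fixed uniformly for $\beta\in[1/m,m]$ and for potentials of norm at most $\|V_0\|_\infty+3$.

Write $P_\beta(V)$ for the free energy. It is $m$-Lipschitz in $V$. It is convex and locally bounded in $\beta$, and hence Lipschitz on $[1/m,m]$, uniformly for the potentials considered.

Let $\varepsilon>0$. We claim that, if $O\subset\Omega$ is a small enough ball and $0\le\chi\le1$ is continuous and supported in $O$, then
$$
P_\beta(V_0+\theta\chi)\ge P_\beta(V_0)-\varepsilon\qquad\text{for all }\beta\in[1/m,m].\tag{5.6}
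$$
By the Lipschitz bound it is enough to treat finitely many $\beta$, with a smaller $\varepsilon$. For each of them, Lemma 3.1 gives a bounded interval $J$ of heights that achieves $P_\beta(V_0)$ up to $\varepsilon/2$. By minimality, the integer translates of $J$ on which the potential repeats its values up to $\varepsilon/2m$ occur with bounded gaps. Since $T$ has no periodic points, the return times to a small ball $O$ are arbitrarily long. So one of these translates contains no $s$ with $T^s\omega\in O$. This proves (5.6).

Shrink $O$ so that its return times are at least $3N$. Take $\chi=1$ on a nonempty open set $O'\subset O$, and let $\mathcal B=\{s:T^s\omega\in O'\}$. By minimality $\mathcal B$ has bounded gaps.

If $\|V-V_0-\theta\chi\|_\infty<\varepsilon$, let $\nu$ and $\nu'$ be the substrates of $V$ and $V-\theta\chi$. Then $P(\nu')-P(\nu)\le(2m+1)\varepsilon$. For small $\varepsilon<\theta$ all three conditions hold. ∎

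## 6. Incommensurate charges

### 6.1. Proof of Theorem 3.5

Take
$$
\ell=\big\lceil(\varepsilon^{-1}\log(2/\delta))^{1/2}\big\rceil,\qquad \mathcal B=(2\mathbb Z+1)\pi/k .
$$
Note that $\varepsilon\ell^2$ is bounded by an absolute constant. In this subsection all the constants $C,c$ are absolute.

For $z\in\ell\mathbb Z^2$, let $\bar\varphi_z$ be the average of $\varphi$ over $z+[-\ell,\ell]^2$. Let $E_b$, in the block centred at $z$, be the event that among the nine averages $\bar\varphi_{z'}$ with $|z'-z|\le\ell$, one is less than $b$ and one is not.

*Separation.* On the coarse torus, call an edge closed if exactly one of the averages at its ends is less than $b$. The coarse sites within $\ell$ of $\Gamma^-$ form a connected set on which $\bar\varphi<b$. Those within $\ell$ of $\Gamma^+$ form a connected set on which $\bar\varphi>b$. Lemma 4.1 gives a loop, of diameter $d$ in the original units.

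Every face that this loop visits has a closed side, so $E_b$ occurs at every coarse site that it passes. These sites contain a chain of $m\ge\max\{1,d/\ell\}$ blocks. One of $\Gamma^\pm$ lies within $2d+2\ell\le10\ell m$ of its first centre.

*Rarity.* Let $\bar\varphi_B$ be the average of $\varphi$ over a block $B$, and let $W$ be the average of $(\varphi-\bar\varphi_B)^2$ over $B$. By the Cauchy–Schwarz inequality, $E_b$ implies $|\bar\varphi_B-b|\le4\sqrt W$. Hence $X\ge j\ge2$ implies $k^2W\ge j/100$.

If $E_b$ occurs and $k^2W<1/100$, then the average of $k^2(\varphi-b)^2$ over the block is less than $0.17$. In that case we have the event
$$
F:=\{\text{the average of }1+\cos k\varphi\text{ over the block is at most }0.1\}.
$$
So it suffices to prove, for large $M$,
$$
\|F\|\le\delta/2,\qquad\|k^2W\ge j/100\|\le(\delta/2)^j\quad\text{for all }j\ge1.\tag{6.1}
$$

If $F$ occurs in every block of a tiling, the average of $\cos k\varphi$ over the torus is at most $-0.8$. Adding $\pi/k$ to all heights then multiplies the weight by at least $e^{\varepsilon M^2}$. By Lemma 3.1, $\limsup_M\|F\|\le e^{-64\varepsilon\ell^2}$. This gives the first bound.

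For the second, let $\mathbb P^0$ be the law of the gradients of the Gaussian free field with interaction $U$ on $\mathbb T_M$. The potential is bounded by $1.1\varepsilon$ per site. Also, the oscillation of the free field is at most $M^3/2$ with probability tending to one. Hence $\mathbb P_M\le Ce^{3\varepsilon M^2}\mathbb P^0$ on events that depend only on height differences.

By the Poincaré inequality in a square, the quadratic form $\mathcal Q=c\beta\sum_BW_B$, summed over a tiling, is at most $\frac\beta4\sum_{x\sim y}(\varphi_x-\varphi_y)^2$ for small $c$. Diagonalizing it gives $\mathbb E^0e^{\mathcal Q}\le e^{2\mathbb E^0\mathcal Q}$. Since $\mathbb E^0(\varphi_x-\varphi_y)^2\le C\beta^{-1}\log(2+|x-y|)$, we obtain $\mathbb E^0e^{\mathcal Q}\le\ell^{Cn}$. Markov's inequality and (3.2) now give
$$
\|k^2W\ge j/100\|\le C\ell^Ce^{-c\beta j/k^2}\le C\varepsilon^{-C}\varepsilon^{cj/c_0}.
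$$
As $\varepsilon\le1/2$, this proves (6.1) for small $c_0$. ∎

### 6.2. Proof of Lemma 3.6

We use two published results.

a. [Hartman and Watson, 1974] For $z>0$ there is a random variable $t\in(0,\infty)$ with $I_{|m|}(z)/I_0(z)=\mathbb E\,e^{-tm^2/2}$ for all $m\in\mathbb Z$, where $I_m$ is the modified Bessel function. Equivalently,
$$
e^{z\cos y}=I_0(z)\,\mathbb E\sum_{m\in\mathbb Z}e^{-tm^2/2}e^{imy}.
$$
Since $I_m(z)\ge(z/2)^m/m!$ for $m\ge0$, we have $\mathbb P(t\le\tau)>0$ for every $\tau>0$.

b. [Regev and Stephens-Davidowitz, 2017, Section 4] For a positive definite matrix $\mathsf A$ and $\theta\in\mathbb R^d$, the ratio
$$
\sum_{m\in\mathbb Z^d}e^{-m\cdot\mathsf Am/2}\cos(m\cdot\theta)\Big/\sum_{m\in\mathbb Z^d}e^{-m\cdot\mathsf Am/2}\tag{6.2}
$$
is positive and non-decreasing in $\mathsf A$, in the order of quadratic forms. This is their monotonicity of the periodic Gaussian function in its covariance, after Poisson summation.

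By adding large multiples of squares of linear forms to $\mathsf A$, we see that (6.2) also does not decrease when both sums are restricted to a rational subspace.

If $\nu_0$ is the counting measure, Poisson summation lets us regard it as one more cosine, with frequency $2\pi$ and $t\equiv0$. We relabel the frequencies so that in either case $q_1/q_2$ is irrational.

Let $\zeta$ be the harmonic extension of $\xi$ to $\Lambda_L$. Write $\varphi=\zeta+\psi$, and let $\mathcal G=(-\beta\Delta)^{-1}$ be the Dirichlet covariance of the free field $\psi$. Take independent variables $t_{x,j}$ as in a. Integrating over $\psi$ gives
$$
\frac{Z_L(\xi)}{Z_L(0)}=e^{-\frac\beta2\sum(\zeta_x-\zeta_y)^2}\,\frac{\mathbb E\,\Theta_t(\zeta)}{\mathbb E\,\Theta_t(0)},
$$
where
$$
\Theta_t(\zeta)=\sum_{m}\exp\Big\{-\tfrac12\sum_{x,j}t_{x,j}m_{x,j}^2-\tfrac12\langle Q,\mathcal GQ\rangle\Big\}\cos\langle Q,\zeta\rangle,\qquad Q_x=\sum_jq_jm_{x,j}.\tag{6.3}
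$$
The sum is over integers $m_{x,j}$. The quadratic form in (6.3) is positive definite, because $t_{x,j}=0$ for at most one index $j$.

Fix $\tau>0$. Let $A(t)$ be the set of sites where $t_{x,1}\le\tau$ and $t_{x,2}\le\tau$. It is a Bernoulli set of some density $p=p(\tau)>0$. Continued fractions give coprime pairs $(n_1,n_2)$ with arbitrarily large $\mathsf n^2:=n_1^2+n_2^2$ and
$$
0<k:=n_1q_1+n_2q_2\le C/\mathsf n .
$$
For such a pair and for $A\subset\Lambda_L$, define
$$
\vartheta(y)=\sum_{m\in\mathbb Z}e^{-\tau\mathsf n^2m^2/2}e^{imy},\qquad
\Theta^A(\zeta)=\mathbb E_\psi\prod_{x\in A}\vartheta\big(k(\psi_x+\zeta_x)\big),\qquad
f(A)=\frac{\Theta^A(\zeta)}{\Theta^A(0)}.
$$
We take $\mathsf n$ so large that $0<\vartheta\le2$. By b, $f$ is non-increasing in $A$.

In (6.3), restrict $m_{x,\cdot}$ to the integer multiples of $(n_1,n_2,0,\dots,0)$ for $x\in A(t)$, and to zero elsewhere. Then raise $t_{x,1}$ and $t_{x,2}$ to $\tau$ on $A(t)$. By b,
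$$
\Theta_t(\zeta)\le\Theta_t(0)f(A(t)).
$$
The first factor on the right is non-increasing in $t$, and the second is non-decreasing. Harris' inequality for product measures gives
$$
\frac{\mathbb E\,\Theta_t(\zeta)}{\mathbb E\,\Theta_t(0)}\le\mathbb E f(A(t)).\tag{6.4}
$$

Now let $\tilde\nu$ have density $1-\frac p2+\frac p2\vartheta(ks)$. Expanding the product over the sites gives
$$
\frac{\tilde Z_L(\xi)}{\tilde Z_L(0)}=e^{-\frac\beta2\sum(\zeta_x-\zeta_y)^2}\sum_A\pi(A)f(A),
$$
where $\pi$ is the probability measure proportional to $(p/2)^{|A|}(1-p/2)^{|\Lambda_L\setminus A|}\Theta^A(0)$.

Since $\Theta^{A\cup\{x\}}(0)\le2\Theta^A(0)$, the conditional probability under $\pi$ that $x\in A$, given all other sites, is at most $p$. So $\pi$ is stochastically dominated by the Bernoulli law of density $p$, and
$$
\sum_A\pi(A)f(A)\ge\mathbb Ef(A(t)).
$$
Together with (6.4), this is the inequality of the lemma.

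It remains to check (3.2). The density of $\tilde\nu$ equals $e^{\varepsilon(\cos ks+g(s))}$ with $\varepsilon=pe^{-\tau\mathsf n^2/2}$, and $g\to0$ uniformly as $\mathsf n\to\infty$. Moreover,
$$
k^2\log(1/\varepsilon)\le C^2\Big(\frac\tau2+\frac{\log(1/p)}{\mathsf n^2}\Big).
$$
Choose first $\tau$ small, depending on $\beta$ and the frequencies, and then $\mathsf n$ large. ∎

## Appendix A. Cut-and-project sets

We check the two examples of Theorem 2.1. We use the standard fact that, for every nonempty bounded open interval $I$, the set $\{s:s^\star\in I\}$ has gaps bounded above and away from zero; see [Baake and Grimm, 2013, Chapter 7].

In case a, after changing the sign of $s^\star$ if necessary, the substrate is the counting measure $\nu_\theta$ on
$$
\{s:s^\star+\theta\in[0,w)\}
$$
for some $\theta$ and some $w>0$. Define $\nu^-_\theta$ in the same way, with $(0,w]$ in place of $[0,w)$. For $(b,b^\star)\in\mathcal L$ we have $\nu_\theta(b+\cdot)=\nu_{\theta+b^\star}$.

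On a bounded interval, $\nu_{\theta'}$ agrees with $\nu_\theta$ when $\theta'$ is slightly larger than $\theta$. It agrees with $\nu^-_\theta$ when $\theta'$ is slightly smaller. Hence each $\nu_\theta$ is repetitive, and its hull contains the two measures $\nu_\theta,\nu^-_\theta$ taken at $\theta=0$, as well as their translates. Call these two measures $\mu$ and $\mu^-$.

If $w$ is not of the form $s^\star$, then $\mu$ and $\mu^-$ differ only at $0$. So (H1) holds.

If $w=s_1^\star$, then $s_1\ne0$, and the two measures differ exactly at $0$ and $s_1$. They are exchanged by the reflection $s\mapsto s_1-s$. Translate $s_1/2$ to the origin. Both measures become symmetric except at $\pm s_1/2$, and one of them has its larger weight on the positive side. So (H2) holds, with $s_*=|s_1|/2$.

In case b the argument is the same, with $s\in\mathbb Z$, with $s^\star=s\alpha\bmod1$, and with the weights $g_1,g_0$ in place of $1,0$. ∎

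## References

Aizenman, M. and Grimmett, G. (1991). Strict monotonicity for critical points in percolation and ferromagnetic models. *J. Stat. Phys.* 63, 817–835.

Aizenman, M., Harel, M., Peled, R. and Shapiro, J. (2021). Depinning in integer-restricted Gaussian fields and BKT phases of two-component spin models. arXiv:2110.09498.

Baake, M. and Grimm, U. (2013). *Aperiodic Order, Vol. 1*. Cambridge University Press.

Bauerschmidt, R., Park, J. and Rodriguez, P.-F. (2024). The Discrete Gaussian model, I and II. *Ann. Probab.* 52.

Biskup, M. (2009). Reflection positivity and phase transitions in lattice spin models. *Lecture Notes in Math.* 1970, 1–86.

Bricmont, J., El Mellouki, A. and Fröhlich, J. (1986). Random surfaces in statistical mechanics: roughening, rounding, wetting. *J. Stat. Phys.* 42, 743–798.

Brydges, D. and Federbush, P. (1980). Debye screening. *Comm. Math. Phys.* 73, 197–246.

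Chui, S. T. and Weeks, J. D. (1976). Phase transition in the two-dimensional Coulomb gas, and the interfacial roughening transition. *Phys. Rev. B* 14, 4978.

Cohen-Alloro, O. and Peled, R. (2020). Rarity of extremal edges in random surfaces and other theoretical applications of cluster algorithms. *Ann. Appl. Probab.* 30; arXiv:1711.00259.

Evertz, H. G., Hasenbusch, M., Marcu, M., Pinn, K. and Solomon, S. (1991). Stochastic cluster algorithms for discrete Gaussian (SOS) models. *Phys. Lett. B* 254, 185–191.

Fröhlich, J., Israel, R., Lieb, E. H. and Simon, B. (1978). Phase transitions and reflection positivity. I. *Comm. Math. Phys.* 62, 1–34.

Fröhlich, J. and Lieb, E. H. (1978). Phase transitions in anisotropic lattice spin systems. *Comm. Math. Phys.* 60, 233–267.

Fröhlich, J. and Spencer, T. (1981). The Kosterlitz–Thouless transition in two-dimensional abelian spin systems and the Coulomb gas. *Comm. Math. Phys.* 81, 527–602.

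Garg, A. and Levine, D. (1987). Faceting and roughening in quasicrystals. *Phys. Rev. Lett.* 59, 1683.

Glimm, J., Jaffe, A. and Spencer, T. (1975). Phase transitions for $\phi^4_2$ quantum fields. *Comm. Math. Phys.* 45, 203–216.

Hartman, P. and Watson, G. S. (1974). "Normal" distribution functions on spheres and the modified Bessel functions. *Ann. Probab.* 2, 593–607.

Henley, C. L. and Lipowsky, R. (1987). Interface roughening in two-dimensional quasicrystals. *Phys. Rev. Lett.* 59, 1679.

Lammers, P. (2022). A dichotomy theory for height functions of the BKT transition. arXiv:2211.14365.

Lipowsky, R. and Henley, C. L. (1988). Equilibrium crystal shapes of ideal and random quasicrystals. *Phys. Rev. Lett.* 60, 2394.

Miłoś, P. and Peled, R. (2015). Delocalization of two-dimensional random surfaces with hard-core constraints. *Comm. Math. Phys.* 340, 1–46.

OpenAI (2026). BKT universality for height and planar spin fields. Preprint, github.com/openai/math.

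Regev, O. and Stephens-Davidowitz, N. (2017). An inequality for Gaussians on lattices. *SIAM J. Discrete Math.* 31, 749–757.

Sheffield, S. (2005). Random surfaces. *Astérisque* 304.

Toner, J. (1991). Simple model of kinetic roughening of quasicrystalline surfaces. *Phys. Rev. B* 43.

Yang, W.-S. (1987). Debye screening for two-dimensional Coulomb systems at high temperatures. *J. Stat. Phys.* 49, 1–32.
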